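\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
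\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dev}{dev}

\title[Cocompact discontinuous groups for space forms]{Global rigidity and Zariski-dense cocompact discontinuous groups for pseudo-Riemannian space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57S30. Secondary: 22E40, 53C24, 53C50, 32Q30.}
\keywords{discontinuous group; Clifford--Klein form; space form; anti-de Sitter manifold; Zariski-dense subgroup; rigidity}

\begin{document}

\begin{abstract}
Kannaka and Kobayashi determined when a standard compact quotient of a reductive homogeneous space has small deformations that are non-standard or Zariski-dense. For the space forms $SO(p,q)/SO(p,q-1)$ we study the same questions for \emph{all} compact quotients.

If $q=2$ and $p\ge 12$, or if $q\ge 3$ and $p\ge 3q^2+5q-2$, we prove that every compact quotient is standard. This establishes Zeghib's conjecture on closed anti-de Sitter manifolds in dimension at least $13$, and Kobayashi's space form conjecture outside finitely many signatures. In dimension $5$ we disprove Zeghib's conjecture, by constructing a Zariski-dense cocompact discontinuous group for $SO(4,2)/SO(4,1)$.
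\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X=G/H$ be a homogeneous space of reductive type whose isotropy group $H$ is non-compact. Two problems about its compact quotients are the subject of this article.

\begin{problem}\label{prob:standard}
Is every cocompact discontinuous group for $X$ standard? If not, can such a group be Zariski-dense in $G$?
\end{problem}

\begin{problem}\label{prob:existence}
Can $X$ have a compact quotient without having a standard one?
\end{problem}

Here a \emph{discontinuous group} for $X$ is a discrete subgroup of $G$ acting freely and properly discontinuously on $X$. It is \emph{standard} if it lies in a closed reductive subgroup that acts properly on $X$. We treat both problems for the space forms
\[
X(p,q):=\{x\in\R^{p,q}\mid \langle x,x\rangle=-1\}\simeq SO(p,q)/SO(p,q-1)\qquad(p\ge1,\ q\ge2),
\]
of signature $(p,q-1)$ and curvature $-1$. The case $q=2$ is anti-de Sitter space. The groups $U(n,1)$, $Sp(n,1)$ and $Spin(8,1)$ provide standard compact quotients when
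\begin{equation}\label{eq:list}
(p,q)=(2n,2),\quad(4n,4),\quad(8,8),
\end{equation}
respectively (\cite{Kul,KY}).

The local form of Problem~\ref{prob:standard} is well understood. Following work of Goldman~\cite{Gol}, Kobayashi~\cite{Ko98} and Kassel~\cite{Kas}, Kannaka and Kobayashi~\cite[Thm.~2.9]{KK} classified the cases in which a standard compact quotient has a non-standard, or Zariski-dense, \emph{small deformation}. Among the space forms this happens only for $(p,q)=(2,2)$ and $(4,4)$.

Their theorem does not concern groups that are far from the standard ones. Such groups do occur: for $SO(2n,2)/U(n,1)$ they were found by Lee--Marquis~\cite{LM} and Monclair--Schlenker--Tholozan~\cite{MST}. For anti-de Sitter space, however, Zeghib~\cite{Zeg} asked whether every compact quotient of $X(2n,2)$ is standard when $n\ge2$, and the answer was conjectured to be affirmative \cite[Question~2.1]{BBD}. We call this \emph{Zeghib's conjecture}. To our knowledge it was open for every $n\ge2$.

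As for Problem~\ref{prob:existence}, Kobayashi's \emph{space form conjecture}~\cite{Ko01} predicts that $X(p,q)$ has compact quotients only in the cases \eqref{eq:list}. The strongest known obstruction is due to Kassel--Morita--Tholozan~\cite{KMT}: $q$ is at most the Hurwitz--Radon number $\rho(p)$. For each $q\ne2,4$ this leaves infinitely many $p$ undecided. See Li~\cite{Li} for a recent related obstruction.

Our first result removes the restriction to small deformations when $p$ is large.

\begin{theorem}\label{thm:rigid}
Suppose that $q=2$ and $p\ge12$, or that $q\ge3$ and $p\ge3q^2+5q-2$. Then every cocompact discontinuous group $\Gamma$ for $X(p,q)$ is standard.

More precisely, if such a $\Gamma$ exists, then $(p,q)=(2n,2)$ or $(4n,4)$, and a finite-index subgroup of $\Gamma$ is conjugate in $O(p,q)$ to a cocompact lattice of $U(n,1)$ or $Sp(n,1)\cdot Sp(1)$, respectively.
\end{theorem}

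\begin{corollary}\label{cor:spaceform}
Zeghib's conjecture holds in every dimension $2n+1\ge13$. The space form conjecture holds for all but finitely many pairs $(p,q)$, and for every pair with $q\ge21$.
\end{corollary}

For example, $X(p,3)$ has no compact quotient if $p\ge40$. This also disproves the competing conjecture \cite[Conj.~1.14]{KMT}, which predicts compact quotients whenever $q\le\rho(p)$.

Some lower bound on $p$ is necessary, even where \cite{KK} rules out non-standard deformations.

\begin{theorem}\label{thm:exotic}
The five-dimensional anti-de Sitter space $X(4,2)$ has a cocompact discontinuous group $\Gamma$ that is Zariski-dense in $SO(4,2)$. Thus Zeghib's conjecture is false for $n=2$.

The group $\Gamma$ is the fundamental group of an aspherical complex projective surface, and none of its finite-index subgroups is isomorphic to a cocompact lattice of $U(2,1)$.
\end{theorem}

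Examples of this kind exist in no higher dimension.

\begin{theorem}\label{thm:kahler}
Let $n\ge3$. A cocompact discontinuous group for $X(2n,2)$ that is isomorphic to the fundamental group of a closed aspherical K\"ahler manifold is standard.
\end{theorem}

In particular, for $n\ge3$, no cocompact lattice of $U(n,1)$ has a Zariski-dense embedding in $O(2n,2)$ that acts properly on $X(2n,2)$. This answers the second question of \cite[Sect.~2.2]{BBD} in that range.

\begin{remark}
We do not settle Zeghib's conjecture in dimensions $7$, $9$ and $11$, nor the space form conjecture in full. The remaining cases are listed in Section~\ref{sec:open}.
\end{remark}

The proofs of Theorems~\ref{thm:rigid} and~\ref{thm:kahler} use a flow on the Riemannian symmetric space that decreases $p$-dimensional volume. Contracting volume by averaging over a conformal density is an idea of Besson--Courtois--Gallot~\cite{BCG}. Its formulation as a flow, and its use against complex subvarieties, are due to Connell--McReynolds--Wang~\cite{CMW}. The new point is the choice of density. By a theorem of Kassel--Tholozan~\cite{KT}, the limit set of $\Gamma$ partitions the null cone into isotropic planes, and we average these planes against the \emph{uniform} measure on null rays. The moments of this measure are known exactly, and this yields an estimate that is sharp at the standard examples.

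Theorem~\ref{thm:exotic} combines Simpson's uniformization method~\cite{Sim} with a branched cover of the complete quadrilateral, of the kind studied by Hirzebruch~\cite{Hir}. A maximum principle then produces an anti-de Sitter structure on a circle bundle. This last step is modelled on the three-dimensional constructions of Deroin--Tholozan~\cite{DT} and Alessandrini--Li~\cite{AL}.

Section~\ref{sec:facts} recalls known results and compares our theorems with \cite{KK}. The flow is introduced in Section~\ref{sec:flow} and estimated in Section~\ref{sec:estimate}. Section~\ref{sec:surface}, which is independent of these two, contains the construction in dimension five. The proofs are completed in Section~\ref{sec:proofs}.

\subsection*{Notation and Conventions}
\begin{itemize}
\item From now on $V=\R^{p,q}$, $X=X(p,q)$ and $G=SO_0(p,q)$, unless stated otherwise.
\item A cocompact discontinuous group is finitely generated. By Selberg's lemma we pass to a finite-index subgroup and assume it to be torsion-free and contained in $G$.
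\item The transpose of $A$ is $A^T$, and $|A|$ is its Hilbert--Schmidt norm.
\end{itemize}

\section{Compact quotients of space forms}\label{sec:facts}

\subsection{Results of Kobayashi, Kassel--Tholozan, Kassel--Morita--Tholozan and Zeghib}

For a reductive group $L$, let $d(L)$ be the dimension of its Riemannian symmetric space.

\begin{fact}[{Kobayashi~\cite[Cor.~5.5]{Ko89}}]\label{fact:cd}
A torsion-free discontinuous group $\Gamma$ for a homogeneous space $G/H$ of reductive type satisfies $\cd_\R\Gamma\le d(G)-d(H)$. Equality holds if and only if $\Gamma$ is cocompact. For $X(p,q)$ the bound is $p$.
\end{fact}

Let $p>q$, and let $\cF$ be the manifold of totally isotropic $q$-planes in $V$. Two planes $P,P'\in\cF$ are \emph{transverse} if $P\cap P'^\perp=0$. Fix transverse planes $P_\pm$. In a Cartan decomposition $g=kak'$, the element $a$ acts on $P_+$ with eigenvalues $e^{\mu_1(g)}\ge\dots\ge e^{\mu_q(g)}\ge1$, on $P_-$ with the inverse eigenvalues, and trivially on $(P_++P_-)^\perp$.

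\begin{fact}[{Kassel--Tholozan~\cite[Sect.~1]{KT}; see also \cite{GGKW}}]\label{fact:anosov}
Let $p>q\ge2$. A cocompact discontinuous group $\Gamma$ for $X$ is word hyperbolic, and is Anosov with respect to the stabilizer of $P_+$. Consequently:
\begin{enumerate}
\item There is an equivariant homeomorphism from $\partial\Gamma$ onto a compact set $\Lambda\subset\cF$, whose elements are pairwise transverse.
\item There are $c,c'>0$ such that $\mu_q\ge c\mu_1-c'$ on $\Gamma$.
\item If $\gamma_j=k_ja_jk_j'$ are distinct elements of $\Gamma$, then every accumulation point of $k_jP_+$ lies in $\Lambda$.
\end{enumerate}
\end{fact}

Since $\cd_\R\Gamma=p\ge2$, the group $\Gamma$ is non-elementary. Hence it acts minimally on $\Lambda$, and cocompactly on triples of distinct points of $\Lambda$.

\begin{fact}[{Kassel--Morita--Tholozan~\cite[Thm.~1.7]{KMT}}]\label{fact:kmt}
If $X(p,q)$ has a compact quotient, then $q\le\rho(p)$. Here $\rho(p)=8a+2^b$ when $p$ is an odd multiple of $2^{4a+b}$ with $0\le b\le3$.
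\end{fact}

\begin{fact}[{Zeghib~\cite{Zeg}; see \cite[Sect.~2.2]{BBD}}]\label{fact:zeghib}
Let $n\ge2$. A cocompact discontinuous group for $X(2n,2)$ is either virtually conjugate to a cocompact lattice of $U(n,1)$, or Zariski-dense in $SO(2n,2)$.
\end{fact}

\subsection{Comparison with the classification of small deformations}

In \cite[Question~2.5]{KK}, (Q2) asks for a non-standard small deformation and (Q3) for a Zariski-dense one. Both have the answer ``no'' in every row of Table~\ref{tab:global}.

\begin{table}[ht]
\centering\small
\begin{tabular}{c|c|c|c}
Case in \cite{KK} & $G/H$ & range & compact quotients\\ \hline
1 & $SU(2n,2)/Sp(n,1)$ & $n=1$ & some are Zariski-dense\\
4-1 & $SO(2n,2)/SO(2n,1)$ & $n=2$ & some are Zariski-dense\\
4-1 & $SO(2n,2)/SO(2n,1)$ & $n\ge6$ & all are standard\\
1'-1 & $SU(2n,2)/SU(2n,1)$ & $n\ge17$ & all are standard\\
2-1 & $SU(2n,2)/U(2n,1)$ & $n\ge17$ & all are standard\\
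5-1 & $SO(4n,4)/SO(4n,3)$ & $n\ge17$ & all are standard
\end{tabular}
\medskip
\caption{Global answers in cases with no non-standard small deformation.}\label{tab:global}
\end{table}

For group manifolds of simple groups, \cite[Thm.~2.21~(3)]{KK} shows that the standard groups $\Gamma_H\times\Gamma_L$ considered there have no Zariski-dense deformation. Here too the global answer can be different.

\begin{corollary}\label{cor:table}
\begin{enumerate}
\item The last column of Table~\ref{tab:global} holds.
\item For $G=SO_0(4,2)$, the group manifold $(G\times G)/\diag G$ has a cocompact discontinuous group $\Gamma\times\Gamma'$ that is Zariski-dense in $G\times G$.
\end{enumerate}
\end{corollary}

\section{A flow attached to the limit set}\label{sec:flow}

Throughout this section $p>q\ge2$, and $\Gamma$ is a cocompact discontinuous group for $X$ with limit set $\Lambda$. We proceed in three steps.
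\begin{description}
\item[Step 1] Construct a $\Gamma$-invariant vector field and compute its divergence along $p$-planes.
\item[Step 2] Show that its flow cannot contract all $p$-planes uniformly.
\item[Step 3] Show that $\Gamma$ is standard if $\Lambda$ is arbitrarily close to being linear.
\end{description}
The estimate that connects Steps 2 and 3 is proved in Section~\ref{sec:estimate}.

\subsection{Step 1 (The vector field)}

\begin{lemma}\label{lem:partition}
Every non-zero null vector $\xi\in V$ lies in a unique plane $P(\xi)\in\Lambda$, and $P(\xi)$ depends continuously on $\xi$.
\end{lemma}

\begin{proof}
Choose $x_j\in X$ converging projectively to $\xi$. By cocompactness, $x_j=\gamma_jx_j'$ with $x_j'$ bounded, and we may assume the $\gamma_j=k_ja_jk_j'$ distinct. Then $\mu_q(\gamma_j)\to\infty$.

The form is positive semidefinite on $P_-^\perp$, whereas the bounded vectors $k_j'x_j'$ have square $-1$. Their $P_+$-components in $V=P_+\oplus P_-^\perp$ are therefore bounded away from zero. It follows that $\xi$ lies in an accumulation point of $k_jP_+$, which belongs to $\Lambda$. Transversality gives uniqueness, and compactness of $\Lambda$ then gives continuity.
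\end{proof}

Let $Y$ be the Riemannian symmetric space of $G$, that is, the set of negative definite $q$-planes in $V$. For $y\in Y$ put $F=y$ and $E=y^\perp$. Reversing the sign of the form on $F$ gives a Euclidean inner product $(\cdot,\cdot)$ on $V$, with norm $|\cdot|_y$. We give $T_yY=\Hom(F,E)=E\otimes F$ the Hilbert--Schmidt inner product.

Each null ray contains a unique vector $e+u$ with $e\in F$ and $u\in E$ of length one. Let $\nu_y$ be the uniform probability measure on these pairs $(e,u)$. We write $\int$ for integration against $\nu_y$, and $\|\cdot\|$ for the norm of $L^2(\nu_y)$. The plane $P(e+u)$ is the graph of a linear map $\eta=\eta_y(e,u)\colon F\to E$ satisfying
\begin{equation}\label{eq:eta}
\eta^T\eta=I,\qquad \eta e=u.
\end{equation}
Put $z:=u\otimes e\in T_yY$, and define
\[
Z(y):=\int\eta\ \in T_yY.
\]
This is a bounded $\Gamma$-invariant vector field on $Y$.

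With respect to an orthonormal basis $e_1,\dots,e_q$ of $F$, an operator $\Phi$ on $E\otimes F$ has blocks $\Phi_{ij}\in\operatorname{End}(E)$. Its partial transpose $\Phi^\sharp$ has blocks $\Phi_{ji}$. We identify a $p$-dimensional subspace $\Pi\subset T_yY$ with the orthogonal projection onto it, and set
\[
D(y,\Pi):=-\sum_{a=1}^p(\nabla_{v_a}Z,v_a),
\]
where $v_1,\dots,v_p$ is an orthonormal basis of $\Pi$. Thus $D$ is the rate at which the flow of $Z$ contracts volume along $\Pi$.

\begin{lemma}\label{lem:div}
The field $Z$ is smooth, and
\begin{equation}\label{eq:D}
D(y,\Pi)=p-\int\Big[(\Pi^\sharp\eta,\eta)+(p+q-2)(\Pi z,\eta)\Big].
\end{equation}
\end{lemma}

\begin{proof}
The $G$-invariant measure on the null cone is homogeneous of degree $p+q-2$. Hence, as measures on null rays,
\[
d\nu_{y'}=\big(|\xi|_{y'}/|\xi|_y\big)^{-(p+q-2)}\,d\nu_y.
\]
This expresses $Z(y')$ as the integral against a fixed measure of a family that is smooth in $y'$. So $Z$ is smooth.

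For $v\in T_yY$, let $g_t$ be the group of transvections generated by $e+u\mapsto v^Tu+ve$. It realizes parallel transport along the geodesic $g_ty$. For $\xi=e+u$, the plane $g_t^{-1}P(\xi)$ is the graph of $\eta-t(v-\eta v^T\eta)+O(t^2)$, and $|\xi|_{g_ty}/|\xi|_y=1-t(z,v)+O(t^2)$. Therefore
\[
\nabla_vZ=\int\big[-v+\eta v^T\eta+(p+q-2)(z,v)\,\eta\big].
\]
Finally, $(\eta v^T\eta,v)=\sum_{i,j}(\eta e_i,ve_j)(\eta e_j,ve_i)$, and the sum of this expression over $v=v_1,\dots,v_p$ is $(\Pi^\sharp\eta,\eta)$.
\end{proof}

\subsection{Step 2 (A cycle that cannot shrink)}

The form $\Omega$ below appears in Tholozan's formula for the volume of a compact quotient~\cite{Tho}.

\begin{lemma}\label{lem:form}
There is a closed $G$-invariant $p$-form $\Omega$ on $Y$ whose class in $H^p(\Gamma\backslash Y;\R)$ is non-zero.
\end{lemma}

\begin{proof}
Let $\cY=\{(y,x)\in Y\times X\mid x\in y\}$. The projection $\pi\colon\cY\to Y$ is an oriented $S^{q-1}$-bundle, and $\varpi\colon\cY\to X$ is a bundle with contractible fibres. Define $\Omega$ by integrating $\varpi^*\vol_X$ over the fibres of $\pi$.

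Since $\Gamma\backslash X$ is a closed oriented manifold, $\varpi^*\vol_X$ is non-zero in $H^{p+q-1}(\Gamma\backslash\cY;\R)$. By Fact~\ref{fact:cd}, $H^{p+q-1}(\Gamma\backslash Y;\R)=0$. The Gysin sequence then shows that fibre integration is injective in degree $p+q-1$.
\end{proof}

\begin{proposition}\label{prop:inf}
The infimum of $D(y,\Pi)$ over all $y$ and $\Pi$ is at most $0$.
\end{proposition}

\begin{proof}
Choose a smooth singular $p$-cycle $c$ in $\Gamma\backslash Y$ with $\int_c\Omega\ne0$. The flow $\phi_t$ of $Z$ is complete, because $Z$ is bounded. If $D\ge\varepsilon>0$ everywhere, then the mass of $\phi_t(c)$ is at most $e^{-\varepsilon t}$ times that of $c$. This is impossible, since $\Omega$ is bounded and $\int_{\phi_t(c)}\Omega=\int_c\Omega$.
\end{proof}

\subsection{Step 3 (Linear limit sets)}

Call a triple in $\cF$ \emph{generic} if its members are pairwise transverse and their sum is direct. This is an open condition.

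\begin{lemma}\label{lem:triple}
Let $g_j\in G$, and suppose that $g_j\Lambda$ contains triples converging to a generic triple. Then, along a subsequence, there are $\gamma_j\in\Gamma$ such that $g_j\gamma_j$ is bounded.
\end{lemma}

\begin{proof}
For a pairwise transverse triple $(P_1,P_2,P_3)$, write $V=P_0\oplus P_1\oplus P_2$ with $P_0=(P_1+P_2)^\perp$. Then $P_0$ is positive definite, and the projections $P_3\to P_1$ and $P_3\to P_2$ are isomorphisms. Let $Q(\xi)$ be the square of the $P_0$-component of $\xi\in P_3$. The quadratic form $Q$ is positive definite when the triple is generic. All these data depend continuously and equivariantly on the triple.

By cocompactness on triples, we can choose $\gamma_j$ so that $h_j=g_j\gamma_j$ sends triples $(P_1^j,P_2^j,P_3^j)$ in $\Lambda$ to the given triples, and so that $(P_1^j,P_2^j,P_3^j)$ converges to a triple of distinct, hence pairwise transverse, planes. For $\xi\in P_3^j$ and $j$ large,
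\[
|h_j\xi|^2\le C\,Q(h_j\xi)=C\,Q(\xi)\le C'|\xi|^2
\]
in a fixed Euclidean norm. So $h_j$ is uniformly bounded on $P_3^j$, and therefore on its projections $P_1^j$ and $P_2^j$. It is also uniformly bounded on $P_0^j$, since it maps $P_0^j$ isometrically onto uniformly positive definite subspaces.
\end{proof}

\begin{proposition}\label{prop:linear}
Assume that $p>1+q(q-1)/2$ and $\inf_{y,\Pi}\|\eta_y-q\Pi z\|=0$. Then the stabilizer $L$ of $\Lambda$ in $G$ is a reductive group with finitely many components, and $\Gamma$ is a cocompact lattice in $L$. In particular, $\Gamma$ is standard.
\end{proposition}

\begin{proof}
Take a minimizing sequence $(y_j,\Pi_j)$, and move $y_j$ to a base point $o$ by $g_j\in G$. Let $\eta_j$ be the function attached to $g_j\Lambda$ at $o$. After passing to a subsequence, the planes $g_j\Pi_j$ converge to some $\Pi$, and $\eta_j\to\hat\eta:=q\Pi z$ almost everywhere. By continuity, $\hat\eta$ satisfies \eqref{eq:eta} everywhere.

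The maps $J_i\colon u\mapsto\hat\eta(e_1,u)e_i$ are linear. By \eqref{eq:eta}, $J_i^TJ_i=I$ and $J_i^TJ_k$ is skew-symmetric for $i\ne k$. For a unit vector $u$, the vectors $J_i^TJ_ku$ thus span a space of dimension at most $1+q(q-1)/2<p$. Let $u'$ be a unit vector orthogonal to them. Then $\hat\eta(e_1,u)$ and $\hat\eta(e_1,u')$ have orthogonal images, so the graphs of
\[
\hat\eta(e_1,u),\qquad\hat\eta(e_1,-u),\qquad\hat\eta(e_1,u')
\]
form a generic triple. Perturb these three arguments to points at which $\eta_j$ converges. Lemma~\ref{lem:triple} now applies, and we may assume that $g_j\gamma_j\to h\in G$.

Since $g_j\Lambda=g_j\gamma_j\Lambda$, the function attached to $h\Lambda$ at $o$ is $\hat\eta$. Every plane of $h\Lambda$ is the graph of $\hat\eta(e_1,u)$ for a unique $u$, so $h\Lambda$ is a round $(p-1)$-sphere in a linear subspace of $\Hom(F,E)$. Thus $\Lambda$ is a real algebraic subvariety of $\cF$, and $L$ is the intersection of $G$ with a real algebraic group. Moreover, $\Lambda$ contains a generic triple. Lemma~\ref{lem:triple}, applied to arbitrary sequences in $L$, shows that $L/\Gamma$ is compact. Hence $L$ acts properly on $X$.

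Suppose that the unipotent radical $U$ of the Zariski closure of $L$ is non-trivial. Then $W=V^U\cap(V^U)^\perp$ is a non-zero $\Gamma$-invariant isotropic subspace. By minimality, the smooth map $\xi\mapsto P(\xi)$ sends $\PP(W)$ onto $\Lambda$. This contradicts $\dim\PP(W)\le q-1<p-1$. So $L$ is reductive.
\end{proof}

\section{Estimate of the divergence}\label{sec:estimate}

When $q=2$, rotation of $F$ by a right angle defines the invariant complex structure of $Y$. The next proposition uses no property of $\eta$ other than \eqref{eq:eta}.

\begin{proposition}\label{prop:estimate}
There is $\varepsilon=\varepsilon(p,q)>0$ such that
\[
D(y,\Pi)\ge\varepsilon\,\|\eta-q\Pi z\|^2
\]
in each of the following cases:
\begin{enumerate}
\item $q\ge3$ and $p\ge3q^2+5q-2$;
\item $(p,q)=(2n,2)$ with $n\ge6$;
\item $(p,q)=(2n,2)$ with $n\ge3$, and $\Pi$ is a complex subspace.
\end{enumerate}
\end{proposition}

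\subsection{The case \texorpdfstring{$q\ge3$}{q at least 3}}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}~(1)]
Put
\[
\hat\eta=q\Pi z,\qquad w=\eta-\hat\eta,\qquad\Theta=\tfrac q2(\Pi+\Pi^\sharp)-I.
\]
The operator $\Theta$ is symmetric and traceless, and $\Theta^\sharp=\Theta$. Hence $\tr(\Pi\Theta)=\tr(\Pi^\sharp\Theta)=|\Theta|^2/q$. Since $\int zz^T=I/pq$, both $\eta$ and $\hat\eta$ have $L^2$-norm $\sqrt q$. It follows that
\[
\int(\hat\eta,w)=-\frac{\|w\|^2}2,\qquad
\int(\Pi z,\eta)=1-\frac{\|w\|^2}{2q},\qquad
\int(\Theta\hat\eta,\hat\eta)=\frac{|\Theta|^2}p.
\]
Also $\Pi^\sharp\hat\eta=(\frac2q-1)\hat\eta+\frac2q\Theta\hat\eta$. Substituting $\eta=\hat\eta+w$ in \eqref{eq:D} gives
\begin{equation}\label{eq:Dw}
D=\frac{p-q+2}{2q}\|w\|^2-\frac{2|\Theta|^2}{pq}-4\int(\Theta\Pi z,w)-\int(\Pi^\sharp w,w).
\end{equation}
We bound the last three terms.

For an operator $\Phi$ on $E\otimes F$, write $\Phi(e)=\sum_{i,j}(e,e_i)(e,e_j)\Phi_{ij}$ and $\bar\Phi=\sum_i\Phi_{ii}$. The fourth moments of the sphere in $F$, together with $\Theta_{ij}=\Theta_{ji}$, give
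\begin{equation}\label{eq:moment}
\int\big(\Phi(e)u,\Theta(e)u\big)=\frac{2\tr(\Phi^T\Theta)+\tr(\bar\Phi^T\bar\Theta)}{pq(q+2)}.
\end{equation}
Decompose $w=w_1\otimes e+w_2$, where $w_1=we$ and $w_2e=0$. The identity $\eta e=u$ determines $w_1$:
\[
w_1=u-q\Pi(e)u=-\Theta(e)u.
\]
Put $a=\|w_1\|$, $r=\|w_2\|$, $t=|\Theta\Pi|/\sqrt{pq}$ and $s=|\bar\Theta|/\sqrt{pq}$. Then $\|w\|^2=a^2+r^2$ and $\|\Theta\Pi z\|=t$. Taking $\Phi=\Theta$ in \eqref{eq:moment}, we get
\begin{equation}\label{eq:term1}
\frac{2|\Theta|^2}{pq}=(q+2)a^2-s^2.
\end{equation}
Taking $\Phi=\Theta\Pi$, and using $\tr(\Phi^T\Theta)=|\Phi|^2$ and $|\bar\Phi|\le\sqrt q\,|\Phi|$, we get
\begin{equation}\label{eq:term2}
-4\int(\Theta\Pi z,w)\ge\frac{8t^2-4\sqrt q\,ts}{q+2}-4tr.
\end{equation}

Let $\sigma_i$ be the singular values of $w\colon F\to E$. The non-zero eigenvalues of the operator $(w\otimes w)^\sharp$ on $E\otimes F$ are among the numbers $\sigma_i^2$ and $\pm\sigma_i\sigma_j$ $(i<j)$. Since $\Pi$ is a projection, $(\Pi^\sharp w,w)=\tr\big(\Pi\,(w\otimes w)^\sharp\big)$ is at most the sum of the positive ones, which is $\frac12\big(|w|^2+(\sum\sigma_i)^2\big)$. As $\sum\sigma_i\le|w_1|+\sqrt{q-1}\,|w_2|$, we obtain
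\begin{equation}\label{eq:term3}
\int(\Pi^\sharp w,w)\le a^2+\sqrt{q-1}\,ar+\frac q2r^2.
\end{equation}
Minimizing first over $s$ and then over $t$ shows that
\[
s^2+\frac{8t^2-4\sqrt q\,ts}{q+2}-4tr\ \ge\ \frac{4(q+4)}{(q+2)^2}t^2-4tr\ \ge\ -\Big(q+\frac4{q+4}\Big)r^2.
\]
The hypothesis on $p$ says that $(p-q+2)/2q\ge\frac{3q}2+2$. Hence \eqref{eq:Dw} and \eqref{eq:term1}--\eqref{eq:term3} yield
\[
D\ge\frac{q-2}2a^2-\sqrt{q-1}\,ar+\Big(2-\frac4{q+4}\Big)r^2.
\]
For $q\ge3$ the last coefficient is at least $\frac{10}7$, and $\frac{20}7(q-2)>q-1$. So this quadratic form is positive definite.
\end{proof}

\subsection{The anti-de Sitter case}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}~(2) and (3)]
Let $e'$ be the rotation of $e$ by a right angle, and put $u'=\eta e'$. Then $u'$ is a unit vector orthogonal to $u$. With respect to the frame $(e,e')$, write
\[
2\Pi-I=\begin{pmatrix}A&B^T\\B&C\end{pmatrix},\qquad
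M=\frac{A+C}2,\quad T=\frac{A-C}2,\quad N=\frac{B+B^T}2.
\]
These matrices have operator norm at most $1$. Since $2\Pi-I$ is an involution,
\[
BA=-CB,\qquad BB^T=I-C^2.
\]
The matrix $M$ is traceless and independent of $e$, while the pair $(T,N)$ rotates through twice the angle of $e$. A quarter turn of $e$ replaces $(A,B,C)$ by $(C,-B^T,A)$. The plane $\Pi$ is complex exactly when $T=N=0$.

Let $\tau$ denote the average over $e$ of $\frac1{2n}\tr$. Put
\[
c_k=\tau(C^k),\qquad m^2=\tau(M^2),\qquad s^2=\tau(N^2)=\tau(T^2),
\]
with $m,s\ge0$. Terms of odd degree in $T$ average to zero, so
\begin{equation}\label{eq:ck}
c_1=0,\qquad c_2=m^2+s^2,\qquad c_3=\tau(M^3)+3\tau(MT^2)\ge-m^2-3ms.
\end{equation}
With $w=u'-Bu$, we have $\eta-2\Pi z=-Au\otimes e+w\otimes e'$. Thus $\|\eta-2\Pi z\|^2=c_2+\|w\|^2$.

Formula \eqref{eq:D} now reads
\[
D=n-1-\int\Big[\tfrac12(Cu',u')+(n-1)(Bu,u')+2(Nu,u')\Big].
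\]
Substitute $u'=Bu+w$. Using $2(Bu,u')=1+|Bu|^2-|w|^2$, $\|Bu\|^2=1-c_2$ and $\int(CBu,Bu)=-c_3$, we find
\begin{equation}\label{eq:D2}
D=\frac{n-1}2c_2+\frac{c_3}2-2s^2+\int\Big[\frac{n-1}2|w|^2-\frac12(Cw,w)-\big((2N+CB)u,w\big)\Big].
\end{equation}

Put $\kappa=(Nu,u)$ and $b=(2N+CB)u-n\kappa u$. Since $u'\perp u$, we have $(w,u)=-\kappa$. As $C\le I$, the integrand in \eqref{eq:D2} is at least
\[
\frac{n-2}2|w|^2-(b,w)+n\kappa^2=\frac{n-2}2\Big|w-\frac b{n-2}\Big|^2-\frac{|b|^2}{2(n-2)}+n\kappa^2.
\]
A quarter turn of $e$ changes $N$ into $-N$, and $CB$ into $-AB^T=(CB)^T$. Hence $\int(Nu,CBu)=0$ and $\int\kappa\,(CBu,u)=0$. Therefore
\[
\|b\|^2=4s^2+c_2-c_4+(n^2-4n)\|\kappa\|^2,
\]
and we arrive at
\begin{equation}\label{eq:D3}
D\ge\frac{n-1}2c_2+\frac{c_3}2-\frac{c_2-c_4}{2(n-2)}-2s^2+\frac{n^2\|\kappa\|^2-4s^2}{2(n-2)}+\frac{n-2}2\Big\|w-\frac b{n-2}\Big\|^2.
\end{equation}
Let $D_0$ be the right-hand side without its last term. Since $\|b\|^2$ is bounded by a constant times $c_2$, it suffices to bound $D_0$ below by a positive constant times $c_2$.

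(2). The mean of $\kappa^2$ over $u$ is $\big(2|N|^2+(\tr N)^2\big)/\big(2n(2n+2)\big)$. So $\|\kappa\|^2\ge s^2/(n+1)$, and $n^2\|\kappa\|^2\ge4s^2$ for $n\ge6$. Moreover $\frac{n-1}2-\frac1{2(n-2)}\ge\frac{19}8$ and $c_4\ge0$. By \eqref{eq:ck},
\[
D_0\ge\frac{15}8m^2-\frac32ms+\frac38s^2.
\]
This form is positive definite, because $4\cdot\frac{15}8\cdot\frac38>\frac94$.

(3). Here $s=0$ and $\kappa=0$. Since $c_4\le c_2$ and $n\ge3$, we get $D_0\ge\frac12(c_2+c_3+c_4)$. This is at least $\frac38c_2$, because $1+x+x^2\ge\frac34$ for real $x$.
\end{proof}

\section{Anti-de Sitter 5-manifolds from complex surfaces}\label{sec:surface}

\subsection{A uniformization theorem}

\begin{theorem}\label{thm:uniform}
Let $S$ be a smooth complex projective surface with ample canonical class $K$. Let $\cL$ be a line bundle with first Chern class $l$, and let $\beta\in H^0(S,\Sym^2\Omega^1_S\otimes\cL)$. Assume that:
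\begin{enumerate}
\item[(a)] the discriminant $\det\beta\in H^0(S,K^2\otimes\cL^2)$ has a zero but does not vanish identically;
\item[(b)] $(K+3l)\cdot K<0$;
\item[(c)] $(K+3l)^2=8\,(3c_2(S)-K^2)$.
\end{enumerate}
Then $S$ is aspherical, and a finite-index subgroup of $\pi_1(S)$ is isomorphic to a cocompact discontinuous group for $X(4,2)$.
\end{theorem}

We need two results from the literature.

\begin{fact}[{Simpson~\cite[Thm.~1, Props.~3.4 and 8.1]{Sim}}]\label{fact:simpson}
Let $\cE=\bigoplus\cE^i$ be a graded holomorphic vector bundle of rank $r$ on a smooth projective surface. Let $\theta\colon\cE^i\to\cE^{i+1}\otimes\Omega^1$ be holomorphic, with $\theta\wedge\theta=0$. Suppose that $2r\,c_2(\cE)=(r-1)c_1(\cE)^2$. Suppose also that, for some ample class, every non-zero graded $\theta$-invariant subsheaf of rank less than $r$ has smaller slope than $\cE$.

Then $\cE$ has a Hermitian metric $h$ making the $\cE^i$ orthogonal, such that $\nabla^h+\theta+\theta^*$ is projectively flat. Here $\nabla^h$ is the Chern connection.
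\end{fact}

\begin{fact}[Klingler~\cite{Kli}]\label{fact:klingler}
A closed Lorentzian manifold of constant curvature is geodesically complete.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
\emph{Step 1 (The representation).} Let $\cE^0=\cO_S$, $\cE^1=T_S$ and $\cE^2=\cL$. For $v\in T_S$ define
\[
\theta_v(1)=v,\qquad\theta_v(v')=\beta(v,v')\quad(v'\in\cE^1),\qquad\theta_v(\cE^2)=0.
\]
The symmetry of $\beta$ gives $\theta\wedge\theta=0$. From $c_1(\cE)=l-K$ and $2\operatorname{ch}_2(\cE)=K^2-2c_2(S)+l^2$ we obtain
\[
3\big(8c_2(\cE)-3c_1(\cE)^2\big)=8(3c_2(S)-K^2)-(K+3l)^2,
\]
which vanishes by (c).

We compute slopes with respect to $K$. The slope of $\cE$ is $(lK-K^2)/4$. The bundle $T_S$ is semistable, since $S$ has a K\"ahler--Einstein metric~\cite{Yau}. As $\beta$ is generically non-degenerate, the proper non-zero saturated graded $\theta$-invariant subsheaves are $\cL$, $\mathcal M\oplus\cL$ with $\mathcal M\subset T_S$ of rank one, and $T_S\oplus\cL$. Their slopes are at most
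\[
lK,\qquad\frac{lK}2-\frac{K^2}4,\qquad\frac{lK-K^2}3,
\]
respectively. By (b), $lK<-K^2/3<0$, so each is smaller than the slope of $\cE$.

Let $h$ be the metric given by Fact~\ref{fact:simpson}. The projectively flat connection preserves the form of signature $(2,2)$ that equals $h$ on $\cE^1$ and $-h$ on $\cE^0\oplus\cE^2$. We thus obtain a homomorphism
\[
\varphi\colon\pi_1(S)\to PU(2,2)\simeq SO_0(4,2)/\{\pm1\},
\]
and a $\varphi$-equivariant map $f\colon\tilde S\to Y$ whose differential is $df(v)=\theta_v+\theta_v^*$, up to sign.

\smallskip
\emph{Step 2 (A maximum principle).} Define Hermitian forms on $T_S$ by
\[
g_1(v)=\big|\theta_v|_{\cE^0}\big|^2,\qquad g_2(v)=\big|\theta_v|_{\cE^1}\big|^2.
\]
The form $g_1$ is positive definite and pointwise proportional to $h|_{\cE^1}$. The function $\psi=\det g_2/\det g_1$ is the squared norm of $\det\beta$, viewed as a section of $\big(\cE^0\otimes\cE^2\otimes(\det\cE^1)^{-1}\big)^2$. We claim that $\psi<1$.

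By projective flatness, the curvature of $\nabla^h$ evaluated on $(v,\bar v)$ is $\theta_v^*\theta_v-\theta_v\theta_v^*$ plus a scalar. Its traces on $\cE^0,\cE^1,\cE^2$ are therefore $g_1$, $g_2-g_1$, $-g_2$, up to the contribution of the scalar. That contribution cancels in the line bundle above, whose curvature is thus $4(g_1-g_2)$.

Let $\Box$ be the $g_1$-trace of the complex Hessian. Wherever $\psi>0$, we get
\[
\Box\log\psi=4(\tr_{g_1}g_2-2)\ge8(\sqrt\psi-1)\ge4\log\psi.
\]
Evaluating at a maximum of $\psi$ gives $\psi\le1$. By the strong maximum principle, the set $\{\psi=1\}$ is open as well as closed. It is empty, because $\psi$ has a zero by (a).

\smallskip
\emph{Step 3 (Injectivity of $df(v)$).} Let $v\ne0$, and let $\lambda_1\ge\lambda_2\ge0$ be the singular values of the block
\[
\theta_v^*+\theta_v\colon\cE^1\to\cE^0\oplus\cE^2.
\]
The complexification of $\R^{4,2}$ is the exterior square of $\C^{2,2}$. Hence $df(v)$, as an element of $\Hom(F,E)$, has singular values $\lambda_1+\lambda_2$ and $\lambda_1-\lambda_2$.

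Suppose that $\lambda_1=\lambda_2$. Then the two rows of the block are orthogonal and have equal length. The first condition says that $\beta(v,v)=0$, and the second that $g_1(v)=g_2(v)$. Complete $v$ to a $g_1$-orthogonal basis $(v,v')$ with $g_1(v')=g_1(v)$. In this basis $\det\beta=-\beta(v,v')^2$, which gives $\psi=\big(g_2(v)/g_1(v)\big)^2=1$. This contradicts Step~2. So $df(v)\colon F\to E$ is injective for every $v\ne0$.

\smallskip
\emph{Step 4 (The developing map).} Consider the circle bundle
\[
\mathcal C=\{(\tilde s,x)\in\tilde S\times X\mid x\in f(\tilde s)\}
\]
over $\tilde S$, and the map $\dev\colon\mathcal C\to X$ given by $(\tilde s,x)\mapsto x$. Its differential sends the vertical line onto $F\cap x^\perp$, and sends the horizontal lift of $v$ to $df(v)x\in E$. By Step~3, $\dev$ is a local diffeomorphism.

The group $\hat\Gamma=\{(\gamma,g)\in\pi_1(S)\times SO_0(4,2)\mid\varphi(\gamma)=\pm g\}$ acts freely, properly discontinuously and cocompactly on $\mathcal C$, and $\dev$ is equivariant. By Fact~\ref{fact:klingler}, the pulled-back Lorentzian metric is complete, so $\dev$ is a covering map. A fibre of $\mathcal C\to\tilde S$ maps to a generator of $\pi_1(X)\simeq\Z$. Hence $\dev$ is a diffeomorphism.

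It follows that $\hat\Gamma$ embeds in $SO_0(4,2)$ as a cocompact discontinuous group for $X$. A torsion-free finite-index subgroup of $\hat\Gamma$ maps isomorphically onto a finite-index subgroup of $\pi_1(S)$. Finally, the inclusion of a fibre in $\mathcal C\simeq X$ is a homotopy equivalence, so $\tilde S$ is contractible.
\end{proof}

\subsection{Construction of the surface}

\begin{proposition}\label{prop:example}
There is a triple $(S,\cL,\beta)$ satisfying the hypotheses of Theorem~\ref{thm:uniform}, for which $K^2/c_2(S)=133/47$.
\end{proposition}

\begin{proof}
Let $(a,b)$ be affine coordinates on $\PP^2$, and let $W$ be the blow-up of $\PP^2$ at the four points $(\pm1,\pm1)$. Consider three divisors on $W$:
\begin{itemize}
\item $\Delta_1$, the strict transform of the four lines $a=\pm1$, $b=\pm1$;
\item $\Delta_2$, the strict transform of the two lines $a=\pm b$;
\item $\Delta_3$, the sum of the four exceptional curves.
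\end{itemize}
Their union has ten components and fifteen nodes, with three nodes on each component. There are two nodes within $\Delta_1$, one within $\Delta_2$, eight in $\Delta_1\cap\Delta_3$, and four in $\Delta_2\cap\Delta_3$. Its complement $U$ has Euler characteristic $2$. If $\ell$ is the class of a line, then
\[
\Delta_1\equiv4\ell-2\Delta_3,\quad\Delta_2\equiv2\ell-\Delta_3,\quad K_W\equiv-3\ell+\Delta_3,\quad\ell^2=1,\quad\ell\Delta_3=0,\quad\Delta_3^2=-4.
\]

\emph{The cover.} The function $(1-a^2)/(1-b^2)$ defines a conic fibration $W\to\PP^1$. Its fibres over $0,\infty,1$ are $\{a=\pm1\}$, $\{b=\pm1\}$, $\{a=\pm b\}$, and the exceptional curves are sections. By Selberg's lemma, the $(3,3,9)$ triangle group has a finite quotient $Q$ in which the generators $g_0,g_\infty,g_1$ keep their orders $3,3,9$. The fibration then gives a homomorphism $\pi_1(U)\to Q$. The winding number of the function
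\[
\frac{a-b}{a+b}\left(\frac{(1-a)(1-b)}{(1+a)(1+b)}\right)^3,
\]
which has no zero or pole on $U$, gives a homomorphism $\pi_1(U)\to\Z/9$. Up to conjugacy, the meridians have the following images in $Q\times\Z/9$:
\[
\begin{array}{c|c|c|c}
a=\pm1&b=\pm1&a=\pm b&\text{exceptional curves}\\ \hline
(g_0,\pm3)&(g_\infty,\pm3)&(g_1,\pm1)&(1,\text{a unit})
\end{array}
\]
So the meridians of $\Delta_1,\Delta_2,\Delta_3$ have orders $3,9,9$.

At every node, the two meridians generate the direct product of their cyclic groups. At a node on $\Delta_3$, this is seen by looking first at $Q$ and then at $\Z/9$. At a node of a fibre, the two meridians have the same image in $Q$ and opposite images in $\Z/9$, and it suffices to note that their order is odd.

The normal Galois cover $\pi\colon S\to W$ defined by the kernel of $\pi_1(U)\to Q\times\Z/9$ is therefore given near each node by $(w_1,w_2)\mapsto(w_1^{k_1},w_2^{k_2})$, where $k_1,k_2$ are the two orders. Hence $S$ is a smooth projective surface. Let $d$ be the degree of $\pi$. Then
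\[
K\equiv\pi^*\Big(K_W+\frac23\Delta_1+\frac89\Delta_2+\frac89\Delta_3\Big)\equiv\frac19\pi^*(13\ell-3\Delta_3).
\]
This class is ample, since $13\ell-3\Delta_3\equiv4\ell-3K_W$, with $\ell$ nef and $-K_W$ ample. We have $K^2=\frac{133}{81}d$. Summing Euler characteristics over the strata gives
\[
c_2(S)=d\Big(2-\frac43-\frac69+\frac29+\frac1{81}+\frac8{27}+\frac4{81}\Big)=\frac{47}{81}d.
\]

\emph{The differential.} Let
\[
\beta_0=(1-b^2)\,da^2-(1-a^2)\,db^2.
\]
In the chart $a=1/s$, $b=t/s$, we have
\[
s^5\beta_0=s(1-t^2)\,ds^2-2t(1-s^2)\,ds\,dt+s(1-s^2)\,dt^2.
\]
So $\beta_0$ is a section of $\Sym^2\Omega^1_{\PP^2}\otimes\cO(5)$. Let $\tilde\Delta_i$ be the reduced preimage of $\Delta_i$, with local equation $w=0$ at a general point. The pull-back of $\beta_0$ to $S$ vanishes as follows. By symmetry it is enough to treat one curve of each kind.
\begin{itemize}
\item On $\tilde\Delta_1$, take $1-a=w^3$. Then $\beta_0$ is divisible by $w^3$.
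\item On $\tilde\Delta_2$, take $a-b=w^9$. Then $\beta_0=(a^2-b^2)\,db^2+(1-b^2)\,d(a-b)\,d(a+b)$ is divisible by $w^8$.
\item On $\tilde\Delta_3$, take $1-a=w^9$ and $1-b=tw^9$. Then $1-a^2$ and $1-b^2$ are divisible by $w^9$, while $da$ and $db$ are divisible by $w^8$. So $\beta_0$ is divisible by $w^{25}$.
\end{itemize}
Thus $\beta_0$ defines a holomorphic section $\beta$ of $\Sym^2\Omega^1_S\otimes\cL$, where
\[
\cL=\cO_S\big(5\pi^*\ell-3\tilde\Delta_1-8\tilde\Delta_2-25\tilde\Delta_3\big),\qquad l\equiv\frac19\pi^*(-7\ell+\Delta_3).
\]

\emph{The hypotheses.} The discriminant of $\beta_0$ is not identically zero, and $(K+l)\cdot K=\frac{54}{81}d\ne0$. This gives (a). Next, $K+3l\equiv-\frac89\pi^*\ell$, which gives (b). Finally,
\[
(K+3l)^2=\frac{64}{81}d=8\cdot\frac{141-133}{81}d=8\,(3c_2(S)-K^2),
\]
which is (c).
\end{proof}

\begin{remark}
The example was suggested by Appell's hypergeometric system $F_2$. After a projective change of coordinates, $\beta_0$ is the conformal structure attached to that system in the sense of Sasaki--Yoshida~\cite{SY}. The proof does not use this.
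\end{remark}

\section{Proof of main results}\label{sec:proofs}

\subsection{Proof of \texorpdfstring{Theorem~\ref{thm:rigid} and Corollary~\ref{cor:spaceform}}{the rigidity theorem}}

Let $\Gamma$ be as in Theorem~\ref{thm:rigid}. If $q=2$, then $p$ is even by Fact~\ref{fact:kmt}. Propositions~\ref{prop:inf} and~\ref{prop:estimate} give $\inf\|\eta_y-q\Pi z\|=0$. By Proposition~\ref{prop:linear}, $\Gamma$ is a cocompact lattice in a reductive group $L$ acting properly on $X$. It remains to identify $L$.

Since $\Gamma$ is word hyperbolic of cohomological dimension $p$, the symmetric space of $L$ has rank one and dimension $p$. So the identity component of $L$ is the almost direct product of a compact group and a simple group $L'$. The latter is locally isomorphic to
\[
SO(p,1),\qquad SU(p/2,1),\qquad Sp(p/4,1),\qquad\text{or}\quad F_{4(-20)}\ \ (p=16).
\]
Under our hypotheses, $p\ge12$ and $\dim V\le7p/6$. By Weyl's dimension formula, $F_{4(-20)}$ has no non-trivial representation of such small dimension. For the other groups, the only non-trivial irreducible real representation of such small dimension is the natural one on $\mathbb K^{n,1}$, where $\mathbb K=\R,\C,\mathbb H$ and $p=n\dim_\R\mathbb K$.

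Thus $V$ is the orthogonal sum of $\mathbb K^{n,1}$ and a trivial representation. The invariant form on the first summand is unique up to a scalar, and has signature $(p,\dim_\R\mathbb K)$ because $q<p$. The second summand is then negative definite. It must be zero, since $L'$ has no fixed point on $X$. Hence $q=\dim_\R\mathbb K\in\{2,4\}$. Up to conjugacy, the identity component of $L$ contains $SU(n,1)$ or $Sp(n,1)$, and is contained in $U(n,1)$ or $Sp(n,1)\cdot Sp(1)$, respectively. This proves Theorem~\ref{thm:rigid}.

The first assertion of Corollary~\ref{cor:spaceform} is the case $q=2$. By Fact~\ref{fact:kmt} and Theorem~\ref{thm:rigid}, a counterexample to the space form conjecture must satisfy
\begin{equation}\label{eq:left}
q\ne2,4,\qquad q\le\rho(p),\qquad p<3q^2+5q-2.
\end{equation}
The inequality $q\le\rho(p)$ forces $p\ge2048$ when $21\le q\le24$, and $p\ge2^{\lfloor(q-1)/2\rfloor}$ in general. So \eqref{eq:left} implies $q\le20$, and it has finitely many solutions.\qed

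\subsection{Proof of \texorpdfstring{Theorem~\ref{thm:exotic}}{the existence theorem}}

Apply Theorem~\ref{thm:uniform} to the surface of Proposition~\ref{prop:example}. We obtain a cocompact discontinuous group $\Gamma$ for $X(4,2)$, which is the fundamental group of a finite unramified cover $S'$ of $S$.

The signature of $S'$ is $(K^2-2c_2)/3$, so the ratio of its Euler characteristic to its signature is $47/13$. Among closed aspherical $4$-manifolds, the absolute value of this ratio depends only on the commensurability class of the fundamental group. For a compact quotient of the complex $2$-ball it equals $3$. Hence no finite-index subgroup of $\Gamma$ is isomorphic to a cocompact lattice of $U(2,1)$. By Fact~\ref{fact:zeghib}, $\Gamma$ is Zariski-dense.\qed

\subsection{Proof of \texorpdfstring{Theorem~\ref{thm:kahler}}{the K\"ahler case}}

\begin{fact}[Corlette~\cite{Cor}; Siu~\cite{Siu}, Carlson--Toledo~\cite{CT}]\label{fact:siu}
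Let $S$ be a closed K\"ahler manifold, and let $\Gamma\subset SO_0(2n,2)$ be a torsion-free, discrete, Zariski-dense subgroup, where $n\ge2$. Every continuous map $S\to\Gamma\backslash Y$ that is surjective on fundamental groups is homotopic to a harmonic map. If this harmonic map has real rank at least $5$ at some point, then it is holomorphic or anti-holomorphic.
\end{fact}

Suppose that $\Gamma\simeq\pi_1(S)$, with $S$ closed, aspherical and K\"ahler, and that $\Gamma$ is not standard. By Fact~\ref{fact:zeghib}, $\Gamma$ is Zariski-dense. By Fact~\ref{fact:cd}, $S$ has complex dimension $n$. Take a harmonic homotopy equivalence $f\colon S\to\Gamma\backslash Y$. The form $f^*\Omega$ of Lemma~\ref{lem:form} is non-zero, so $f$ has rank $2n\ge6$ somewhere. Hence $f$ is holomorphic or anti-holomorphic.

By Wirtinger's inequality, $f$ minimizes volume in its homotopy class. The derivative of $\vol(\phi_t\circ f)$ at $t=0$ therefore vanishes. This derivative is minus the integral of $D$ over the tangent planes of $f$, taken on the open set where $f$ is an immersion. These planes are complex. By Proposition~\ref{prop:estimate}~(3), we have $\eta_y=2\Pi z$ at each of them. Proposition~\ref{prop:linear} now shows that $\Gamma$ is standard, a contradiction.\qed

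\subsection{Proof of \texorpdfstring{Corollary~\ref{cor:table}}{the corollary}}

(1). The first two rows follow from Theorem~\ref{thm:exotic} and the isomorphisms $SU(2,2)\simeq Spin(4,2)$ and $Sp(1,1)\simeq Spin(4,1)$. The third and sixth rows are cases of Theorem~\ref{thm:rigid}.

For the fourth row, note that $SU(2n,2)/SU(2n,1)=X(4n,4)$. By Theorem~\ref{thm:rigid} and Borel's density theorem, the Zariski closure of a cocompact discontinuous group in $SU(2n,2)$ is reductive and acts properly. The fifth row differs from the fourth only by a compact factor of $H$.

(2). Let $\Gamma$ be as in Theorem~\ref{thm:exotic}, so that $\mu_2\ge c\mu_1-c'$ on $\Gamma$ by Fact~\ref{fact:anosov}. By Kassel~\cite[Thm.~1.4 and Sect.~6]{Kas}, some torsion-free cocompact lattice of $SO_0(4,1)$ has a small deformation $\Gamma'$ in $G$ that is discrete, faithful and Zariski-dense, and on which $\mu_2\le\frac c2\mu_1+c''$ for some $c''$.

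If $\gamma\mathcal K\gamma'^{-1}$ meets $\mathcal K$ for a fixed compact set $\mathcal K\subset G$, then the differences $\mu_i(\gamma)-\mu_i(\gamma')$ are bounded. The two inequalities then bound $\mu_1(\gamma)$ and $\mu_1(\gamma')$. So $\Gamma\times\Gamma'$ acts properly on $G$. Its cohomological dimension is $8=d(G)$, and the action is cocompact by Fact~\ref{fact:cd}.\qed

\section{Remaining cases}\label{sec:open}

The space forms now known to have non-standard compact quotients are $X(2,2)$, $X(4,2)$ and $X(4,4)$.

\begin{question}\label{q:all}
For every other pair $(p,q)$ with $q\ge2$, is each compact quotient of $X(p,q)$ standard?
\end{question}

By Theorem~\ref{thm:rigid} and Fact~\ref{fact:kmt}, only finitely many pairs are left. We do not know the answer for any of them. They are:
\begin{itemize}
\item $(2n,2)$ with $n=3,4,5$, where Theorem~\ref{thm:kahler} gives a partial answer;
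\item $(4n,4)$ with $2\le n\le16$;
\item the solutions of \eqref{eq:left}, which include $(4,3)$ and $(8,8)$.
\end{itemize}
The inequality of Proposition~\ref{prop:estimate} cannot hold for $(p,q)=(4,2)$, by Theorem~\ref{thm:exotic}. On the other hand, its proof ignores the fact that $\eta$ is constant along each plane of $\Lambda$. Using this fact may lower the bounds on $p$.

\begin{question}
Does $X(4,2)$ have infinitely many commensurability classes of Zariski-dense cocompact discontinuous groups?
\end{question}

\end{document}
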